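# Tannaka groups of singular subvarieties and unique factorization on abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Tannaka groups of subvarieties of a simple complex abelian variety of dimension $g\ge 10$, with no assumption on their singularities or codimension. Apart from divisors with two special Euler characteristics, a subvariety with trivial stabilizer has a full special linear, orthogonal or symplectic group if and only if it is not a sum of smaller subvarieties. The same holds on non-simple abelian varieties when the Gauss map is finite. In the simple case we deduce that subvarieties factor uniquely into indecomposable summands, the only relation being Riemann's symmetry of the theta divisor of a Jacobian. We also show, for any $g$ and any semisimple holonomic $\mathscr D$-module with finite Gauss map, that each simple factor of the Tannaka group has rank at least $g-1$.

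## 1. Introduction

Convolution of perverse sheaves attaches to every subvariety of an abelian variety a reductive group with a representation [KW1]. This group controls the monodromy of families of subvarieties, and its size is the geometric input for recent finiteness theorems over number fields [LS, JKLM, KM]. Krämer [K1, K2] has described its weights in terms of the Gauss map. For smooth subvarieties this makes the representation minuscule and leaves a short list of candidates, but for singular ones it gives no such list. The aim of this paper is to compute the group regardless of singularities.

### 1.a. Motivation and overview

Let $A$ be a complex abelian variety of dimension $g$. Subvarieties are closed and irreducible, and $\delta_Z$ denotes the holonomic $\mathscr D_A$-module given by the intersection complex of a subvariety $Z\subset A$. One expects its Tannaka group to be as large as duality allows unless $Z$ has some special geometry. There are two basic instances of this.

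**Example 1.1.** (a) If $Z=Y_1+Y_2$ with $\dim Z=\dim Y_1+\dim Y_2$, then $\delta_Z$ is a summand of $\delta_{Y_1}*\delta_{Y_2}$, so its representation lies in a tensor product. Thus the loci $W_d=C+\dots+C$ in a nonhyperelliptic Jacobian give wedge powers for $\mathrm{SL}_{2g-2}$.

(b) The Fano surface of a cubic threefold, embedded in its five-dimensional intermediate Jacobian, gives the group $E_6$ [K3].

We will show that for $g\ge 10$ sums are essentially the only source of small groups. Results of this kind were known for generic theta divisors [KW2], for many nodal ones [K2], and for smooth ample divisors [LS]. The most general one concerns smooth subvarieties with ample normal bundle and dimension $<(g-1)/2$. Up to certain Euler characteristics, these have a large group unless they are products or symmetric powers of curves [JKLM, KLM]. We remove both the smoothness and the bound on the dimension. As an application, section 2 proves unique factorization for sums of subvarieties.

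### 1.b. The Tannakian framework

We use the setting of [K1, §1.b]. A holonomic module is *negligible* if its Euler characteristic $\chi$ vanishes. Modulo negligible modules, a holonomic module $\mathscr M$ generates under convolution a category $\langle\mathscr M\rangle\simeq \mathrm{Rep}\,G(\mathscr M)$. Characters correspond to skyscrapers [K1, lemma 3.5]. The derived group $G^*(\mathscr M)$ of the identity component is unchanged by pushforward under isogenies [K1, cor. 1.6].

For a subvariety $Z$, let $R_Z$ be the representation given by $\delta_Z$; its dimension is $\chi(\delta_Z)$. We call $Z$ *nondivisible* if no nonzero translation preserves it. It is a *sum* if $Z=Y_1+Y_2$ for subvarieties of positive dimension, and *indecomposable* otherwise. When $Z$ has finite stabilizer, the dimensions in such a sum add up [De, th. VIII.2.2]. For an isogeny $f$, the components of $f^{-1}f(Z)$ are translates of $Z$, so $Z$ is a sum if and only if $f(Z)$ is.

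Put $V=H^0(A,\Omega^1_A)$, so that $T^*A=A\times V$. We say that $\mathscr M$ has *finite Gauss map* if the projection
$$\mathbb P\mathrm{Char}(\mathscr M)\subset A\times \mathbb PV\longrightarrow \mathbb PV$$
is finite. This holds for every $\mathscr M$ if $A$ is simple (lemma 3.1). For smooth $Z$, it holds for $\delta_Z$ exactly when the normal bundle is ample.

### 1.c. Big Tannaka groups

We call $G^*(\delta_Z)$ *big* if it is $\mathrm{SL}(R_Z)$, or $\mathrm{SO}(R_Z)$ or $\mathrm{Sp}(R_Z)$ for a nondegenerate bilinear form.

**Theorem 1.2.** *Let $g\ge 10$, and let $Z\subset A$ be a nondivisible subvariety of dimension $0<d<g$ such that $\delta_Z$ has finite Gauss map. If $Z$ is a divisor, assume $\chi(\delta_Z)\ne 2^{2g-3},2^{2g-2}$. Then $G^*(\delta_Z)$ is big if and only if $Z$ is indecomposable.*

For the two excluded values, the only further possibility is a spin or half-spin representation of $\mathfrak{so}_n$ with $4g-4\le n\le 4g-2$. In that case a resolution $\tilde Z$ has $\chi(\omega_{\tilde Z})=2^{1-g}\chi(\delta_Z)$; see proposition 6.4. We do not know whether such divisors exist. Example 1.1(b) shows that the theorem fails for $g=5$, and we leave the range $6\le g\le 9$ open.

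### 1.d. Three inequalities

The proof rests on three inequalities that hold in every dimension. The first applies also to irregular modules.

**Theorem 1.3.** *If $\mathscr M$ is a semisimple holonomic $\mathscr D_A$-module with finite Gauss map, then every simple factor of $G^*(\mathscr M)$ has rank at least $g-1$.*

The bound is attained by the group $\mathrm{Sp}_{2g-2}$ of a hyperelliptic curve. It shows that on simple abelian varieties of dimension $g\ge10$ no exceptional Tannaka groups occur at all.

The other two inequalities involve the Hodge cocharacter $h$ of Krämer, Lehn and Maculan [KLM]. This has recently also been applied to summands of theta divisors, in work on the generic vanishing conjecture [Ch, MP]. Each weight $\nu$ defines a subvariety $Z_\nu\subset A$ as in [K2]. Theorem 4.2 says that $\dim Z_\nu$ is less than the number of values of $h$ on the Weyl orbit of $\nu$. It follows that for indecomposable $Z$ the Lie algebra is simple and $R_Z$ is a fundamental representation.

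Finally, theorem 5.4 extends the Castelnuovo–de Franchis inequality $\chi(\omega_{\tilde Z})\ge g-d$ of [PP, LP] to all representations of this Lie algebra, whether or not they come from Hodge modules. In section 6 we apply it to the standard representation to deal with wedge powers and spin representations.

## 2. Geometric applications

We first explain what the results say about sums of subvarieties. The *level* of $R_Z$ is the width of its Hodge grading. It equals $\dim Z$ by corollary 4.5.

### 2.a. Unique factorization

The theta divisor of a nonhyperelliptic Jacobian is a sum of $g-1$ curves in two ways, using either $C$ or $-C$. The theorem of Lie and Wirtinger characterizes it by this property [Li], and all its summands were determined in [K4]. It turns out that there is no other relation among sums, whatever the dimensions involved.

**Theorem 2.1.** *Let $A$ be simple with $g\ge10$. Every subvariety $Z\subset A$ with $0<\dim Z<g$ is a sum of indecomposable subvarieties of positive dimension. These are unique up to order and translation, unless there are a nonhyperelliptic curve $C$ and isogenies $A\to B\leftarrow \mathrm{Jac}(C)$ under which $Z$ and a theta divisor have the same image. In that case there are exactly two decompositions, given by $C$ and by $-C$.*

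*Proof.* Existence follows by induction on the dimension. Suppose that $Z$ is a sum and that two decompositions are given. After an isogeny we may assume that $Z$ and all summands $Y$ are nondivisible, and that the Tannaka group of the direct sum of all the $\delta_Y$ is connected.

The summands have codimension at least two. So by theorems 1.2 and 1.3, each $R_Y$ is the standard representation, or its dual, of a single classical factor of rank at least nine. If $Y$ and $Y'$ belong to the same factor, then $R_{Y'}$ is a twist of $R_Y$ or of $R_Y^\vee$ by a character. Hence $Y'$ is a translate of $Y$ or of $-Y$.

Fix a factor and a summand $Y$ belonging to it, and put $\ell=\dim Y$. Let the first decomposition contain $a$ translates of $Y$ and $b$ translates of $-Y$, where we take $b=0$ if $-Y$ is a translate of $Y$. Define $a',b'$ likewise for the second decomposition.

The irreducible representation $R_Z$ is an external tensor product of representations of the simple factors. The one for our factor lies in $R_Y^{\otimes a}\otimes (R_Y^\vee)^{\otimes b}$, so its level is at most $(a+b)\ell$. Summed over all factors, both sides give $\dim Z$. Thus equality holds for each factor, and $a+b=a'+b'$.

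Suppose that $a\ne a'$. Then $R_Y$ is not self-dual, so the factor is $\mathfrak{sl}_n$. The action of the center of $\mathrm{SL}_n$ gives $a-b\equiv a'-b'$ modulo $n$. By theorem 5.4 both outer Hodge numbers of $R_Y$ are at least $g-\ell$. Hence
$$a+b\ \ge\ |a-a'|\ \ge\ n/2\ \ge\ g-\ell .$$
On the other hand $(a+b)\ell\le g-1$ and $\ell\le g-2$. So $\ell=1$ and equality holds throughout.

Thus $Y$ is a curve with $\chi(\delta_Y)=2g-2$. Its normalization $C$ has genus $g$, so $\mathrm{Jac}(C)\to A$ is an isogeny, and $C$ is not hyperelliptic because $-Y$ is not a translate of $Y$. The two decompositions consist of $g-1$ translates of $Y$ and of $-Y$ respectively. Conversely, both decompositions exist in this situation by Riemann–Roch. ∎

The proof shows that if $Z$ is a sum, then the Lie algebra of $G^*(\delta_Z)$ has one classical factor for each of its indecomposable summands, taken up to sign and translation.

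### 2.b. Theta divisors

**Corollary 2.2.** *Let $(A,\Theta)$ be a simple principally polarized abelian variety with $g\ge10$. Then $G^*(\delta_\Theta)$ is the full orthogonal or symplectic group of $R_\Theta$, unless $(A,\Theta)$ is a Jacobian.*

*Proof.* The divisor $\Theta$ is nondivisible and symmetric up to translation. It has rational singularities [EL], so the top Hodge number of $R_\Theta$ is $\chi(\omega_\Theta)=1$. This rules out the exceptions described after theorem 1.2. So if the group is not big, then $\Theta$ is a sum.

In the notation of the previous proof, let $F$ and $F'$ be the top Hodge pieces of $R_Y$ and $R_Y^\vee$. The top piece of $R_\Theta$ gives a line in $F^{\otimes a}\otimes F'^{\otimes b}$ that is stable under the centralizer of $h$. This centralizer contains $\mathrm{SL}(F)$, and it contains $\mathrm{SL}(F)\times \mathrm{SL}(F')$ if $R_Y$ is not self-dual. So $\dim F$ divides $a$ and $\dim F'$ divides $b$. Hence $a+b\ge g-\ell$, which as before forces $\ell=1$. Thus $\Theta$ is a sum of curves, and $(A,\Theta)$ is a Jacobian by [Sr, cor. 3]. ∎

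## 3. Weights and Gauss maps

In this section we realize weights by morphisms to $A$ from a finite cover of projective space, and deduce theorem 1.3. We may assume $g\ge2$.

### 3.a. Finite Gauss maps

**Lemma 3.1.** *Let $\mathscr M$ be a holonomic $\mathscr D_A$-module.*

*(a) If $A$ is simple, then $\mathscr M$ has finite Gauss map.*

*(b) If $\mathscr M$ has finite Gauss map, then so do all simple constituents of convolution products of $\mathscr M$ and its dual. The negligible ones are flat line bundles.*

*(c) If $\mathscr M$ is simple with support $A$ and no component of $\mathrm{Char}(\mathscr M)$ is conormal to a divisor, then $\mathscr M$ is a flat line bundle.*

*Proof.* (a) The tautological one-form vanishes on every subvariety of a conic Lagrangian variety. So if $C\times\{v\}\subset\mathrm{Char}(\mathscr M)$ for a curve $C$ and some $v\neq0$, then $v|_C=0$. Then $C-C$ generates a proper nonzero abelian subvariety.

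(b) By Kashiwara's estimate [Ka, th. 4.27], the fiber over $v$ of the characteristic variety of a convolution lies in the sum of the fibers of the factors. By the index formula, a negligible module with finite Gauss map has its characteristic variety in the zero section.

(c) The module is the minimal extension of a flat bundle defined outside a subset of codimension two. This bundle extends to $A$, and it has rank one because it is simple. ∎

### 3.b. Subvarieties attached to weights

Let $\mathscr M$ be semisimple with finite Gauss map. For very general $v\in\mathbb PV$, let $\Gamma\subset A(\mathbb C)$ be the group generated by the fiber over $v$. The microlocal fiber functor of [K1, th. 1.7 and §§4–5] gives an embedding $\mathrm{Hom}(\Gamma,\mathbb G_m)\hookrightarrow G(\mathscr M)$. Under it, the character of each $\mathscr N\in\langle\mathscr M\rangle$ restricts to the fiber over $v$ of the characteristic cycle $\mathrm{CC}(\mathscr N)$.

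After pushforward under the isogeny whose kernel is the torsion subgroup of $\Gamma$, the embedded group is a torus and $G(\mathscr M)$ is connected [K1, cor. 1.6]. We assume this from now on. Let $G\supseteq G(\mathscr M)$ be a connected reductive group; in this section $G=G(\mathscr M)$. Choose a maximal torus $T\subset G$ containing the above torus, with character group $X$ and Weyl group $W$. Restriction of characters gives a homomorphism $X\to\Gamma$.

Let $\pi:\tilde P\to\mathbb PV$ be the normalization in a finite Galois extension containing the function fields of all components of $\mathbb P\mathrm{Char}(\mathscr M)$. Fix a point $\tilde v$ above $v$. By finiteness of the Gauss map, each point of its fiber over $v$ is the value at $\tilde v$ of a morphism $\tilde P\to\mathbb P\mathrm{Char}(\mathscr M)\to A$. Since $\tilde v$ is very general, evaluation identifies the group generated by these morphisms with $\Gamma$. So we get a homomorphism
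$$X\longrightarrow \mathrm{Mor}(\tilde P,A),\qquad \nu\mapsto\varphi_\nu .$$
For a representation of $G$ with underlying module $\mathscr N$, a comparison of fibers over $v$ gives
$$\deg(\pi)\cdot\mathbb P\mathrm{CC}(\mathscr N)=\sum_\nu(\varphi_\nu,\pi)_*[\tilde P],\tag{3.2}$$
where $\nu$ runs over the weights with multiplicity. We put $Z_\nu=\varphi_\nu(\tilde P)$. Then $Z_{\nu+\nu'}\subseteq Z_\nu+Z_{\nu'}$ and $Z_{n\nu}=[n](Z_\nu)$.

### 3.c. The rank of a simple factor

We write $t$ for the hyperplane class on $\mathbb PV$ and for its pullback to $\tilde P$, which is ample. The following argument is in the spirit of the Barth-type theorem for branched covers in [La].

*Proof of theorem 1.3.* Fix a simple factor of rank $r$, and let $\mathscr N$ correspond to its adjoint representation. By (3.2) the Galois group of $\pi$ permutes the morphisms $\varphi_\alpha$, counted with multiplicity, where $\alpha$ runs over the roots of this factor. Not all of them are constant, since otherwise $\mathscr N$ would be a skyscraper by lemma 3.1(c). Hence $\sum_\alpha\varphi_\alpha^*\theta\ne0$ for an ample class $\theta$. As $H^2(A)=\bigwedge^2H^1(A)$, there are $a,b\in H^1(A,\mathbb Q)$ with
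$$\eta=\sum_\alpha\varphi_\alpha^*a\cup\varphi_\alpha^*b\ \ne\ 0 .$$
This class is Galois invariant, so it is a nonzero multiple of $t$. In particular $\eta^{g-1}\neq0$.

But $\varphi_\alpha^*a$ is linear in $\alpha$. Expanding it in terms of the $r$ simple roots, we can write $\eta$ as a sum of $r$ products of two classes of degree one. Each such product has square zero. So $\eta^{r+1}=0$, and therefore $r\ge g-1$. ∎

## 4. The Hodge level

From now on $Z\subset A$ is nondivisible of dimension $0<d<g$, and $\delta_Z$ has finite Gauss map. Any isogeny maps $Z$ birationally onto a subvariety with the same properties, so we may assume that $\mathscr M=\delta_Z$ is as in section 3.b.

### 4.a. A reminder on Hodge modules

We need the following facts from [KLM, §§2–3]. Viewed as a polarizable complex Hodge module, $\delta_Z$ generates a semisimple Tannakian category $\mathscr C$. Its group $G$ is an extension of a torus by $G(\delta_Z)$ and has the same derived group. For a general unitary character $\alpha$ of $\pi_1(A)$, the functor $\mathscr N\mapsto H^0(A,\mathscr N\otimes\alpha)$ is a fiber functor. Its grading by the Hodge index $p$ comes from a cocharacter $h$ of $G$, and its grading by weight comes from a central cocharacter.

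We represent objects of $\mathscr C$ by modules without negligible summands. We apply section 3.b to $G$, conjugate $h$ to a dominant cocharacter of $T$, and denote its centralizer by $L$. Let $\mathfrak g$ be the derived Lie algebra of $G$.

We extend representations $R$ of $\mathfrak g$ by zero on the center, so their weights lie in $X_{\mathbb Q}$. The *level* $\ell(R)$ is the difference between the largest and the smallest value of $h$ on these weights. For irreducible $R$, the values differ by integers and $\ell(R)$ is additive in the highest weight.

**Lemma 4.1.** *There is a finite set $\Sigma$ of characters of $\pi_1(A)$ such that $H^i(A,\mathscr N\otimes\alpha)=0$ for all $\mathscr N\in\mathscr C$, all $i\ne0$ and all $\alpha\notin\Sigma$.*

*Proof.* By duality and the Künneth formula it suffices to treat $\delta_Z$. The characters violating the vanishing form a finite union of translates of linear subvarieties in the moduli space of flat line bundles [Sch]. If this set is infinite, it contains a line $\{(\mathscr L,\nabla+cv)\mid c\in\mathbb C\}$ with $0\ne v\in V$.

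The sheaf $\mathrm{gr}^F\delta_Z$ on $A\times V$ is Cohen–Macaulay [Sa, lemme 5.1.13]. It is finite over $V\setminus\{0\}$, hence flat there. So its derived fiber over $v$, twisted by $\mathscr L$, has cohomology only in degree zero. By the Rees construction this fiber is the specialization at $c=\infty$ of the twisted de Rham complexes. This contradicts semicontinuity. ∎

### 4.b. The dimension of a weight

**Theorem 4.2.** *For every $\nu\in X$ we have $\dim Z_\nu<\#\{\nu'(h)\mid \nu'\in W\nu\}$.*

*Proof.* For $\mathscr N\in\mathscr C$, let $e_{p,k}(\mathscr N)\in H_{2k}(A,\mathbb Q)$ be the component of dimension $k$ of the Chern character of $\mathrm{gr}_F^p\mathrm{DR}(\mathscr N)$. We regard $e_{p,k}$ as an additive function on the representation ring $\mathbb Z[X]^W$. We claim that for $k\le g-1$,
$$e_{p,k}\text{ vanishes on all elements that involve no weight on which $h$ has the value }p.\tag{4.3}$$

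Identify $\mathrm{Pic}^0(A)$ with the group of unitary characters and put $U=\mathrm{Pic}^0(A)\setminus\Sigma$. By strictness of the Hodge filtration, the Fourier–Mukai transform of $\mathrm{gr}^p_F\mathrm{DR}(\mathscr N)$ restricts on $U$ to a vector bundle with fibers $\mathrm{gr}_F^pH^0(A,\mathscr N\otimes\alpha)$. The sum of these bundles over $p$ defines a tensor functor, as in [K1, prop. 3.1]. Indeed, $\mathrm{gr}_F\mathrm{DR}$ commutes with external products and proper direct images, and the negligible summands of a convolution have no cohomology over $U$.

This functor gives a principal $G$-bundle on $U$, and the grading reduces it to $L$. So the class of the $p$-th bundle depends only on the part of the restricted representation of $L$ on which $h$ has the value $p$. Its $k$-th Chern character is the image of $e_{p,k}$ under
$$H_{2k}(A)\simeq H^{2k}(\mathrm{Pic}^0A)\to H^{2k}(U).$$
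This map is injective for $k\le g-1$ because $\Sigma$ is finite, which proves (4.3).

Next consider the coherent sheaf on $A\times\mathbb PV$ defined by $\mathrm{gr}^F\mathscr N$. By the Koszul resolution its class in $K$-theory is $\sum_p[\mathrm{gr}_F^p\mathrm{DR}(\mathscr N)]\boxtimes\mathscr O(p)$. Its Chern character vanishes in codimension $<g$ and equals $[\mathbb P\mathrm{CC}(\mathscr N)]$ in codimension $g$. So for $k\le g-1$ we obtain
$$\sum_p p^j\,e_{p,k}(\mathscr N)=\begin{cases}0&\text{for } j<k,\\ k!\ \mathrm{pr}_{A*}\bigl(t^{g-1-k}\cdot[\mathbb P\mathrm{CC}(\mathscr N)]\bigr)&\text{for } j=k.\end{cases}\tag{4.4}$$

We apply this to the orbit sum $\sum_{\nu'\in W\nu}e^{\nu'}\in\mathbb Z[X]^W$ with $k=\dim Z_\nu$. Suppose that $h$ takes at most $k$ values on the orbit. By (4.3) at most $k$ of the classes $e_{p,k}$ are nonzero. The equations for $j<k$ form a Vandermonde system, so all these classes vanish. By (3.2) the equation for $j=k$ then reads
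$$\sum_{\nu'\in W\nu}\varphi_{\nu'*}\bigl(t^{g-1-k}\cdot[\tilde P]\bigr)=0 .$$
This is impossible: all terms are effective, and the one for $\nu$ is nonzero since $t$ is ample. ∎

### 4.c. Sums of subvarieties

**Corollary 4.5.**

*(a) Every nontrivial representation of $\mathfrak g$ has positive level.*

*(b) The Hodge indices of $R_Z$ are exactly $0,1,\dots,d$.*

*(c) Suppose that as a representation of $\mathfrak g$ we have $R_Z\subseteq R_1\otimes\dots\otimes R_k$, where $k\ge2$ and the $R_j$ are nontrivial and irreducible with $\sum\ell(R_j)=d$. Then $Z$ is a sum. In particular, if $Z$ is indecomposable, then $\mathfrak g$ is simple and $R_Z$ is fundamental.*

*(d) If $\mathscr N\in\mathscr C$ is simple of level $\ell\le g-2$, then $\dim H^\ell(A,\mathscr N)\le1$.*

*Proof.* (a) If $h$ vanished on the roots of a simple factor, all the corresponding $\varphi_\alpha$ would be constant. This was excluded in section 3.c.

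(b) The indices lie in $[0,d]$. The conormal variety of $Z$ occurs in $\mathrm{CC}(\delta_Z)$, so $Z=Z_\nu$ for a weight $\nu$ of $R_Z$. Now apply theorem 4.2.

(c) Write this weight as $\nu=\nu_0+\nu_1+\dots+\nu_k$, where $\nu_0\in X_{\mathbb Q}$ is $W$-invariant and $\nu_j$ is a weight of $R_j$. For $n$ sufficiently divisible we get
$$[n](Z)\subseteq Z_{n\nu_0}+Z_{n\nu_1}+\dots+Z_{n\nu_k}.$$
By theorem 4.2 the first summand is a point and $\dim Z_{n\nu_j}\le\ell(R_j)$. Since these levels add up to $d$, the inclusion and all the inequalities are equalities. So $[n](Z)$ is a sum by (a), and hence so is $Z$.

For the last claim, $R_Z$ is a faithful irreducible representation of $\mathfrak g\neq0$. If its highest weight is not fundamental, it is the sum of two nonzero dominant weights, and we take $R_1,R_2$ with these highest weights.

(d) By theorem 4.2 and lemma 3.1(c), the support of $\mathscr N$ has dimension at most $\ell$. If its dimension is smaller than $\ell$, then $H^\ell(A,\mathscr N)=0$. Otherwise this group is the space of coinvariants of an irreducible local system. ∎

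## 5. Hodge polynomials of representations

We now study cohomology at the trivial character, where generic vanishing fails. Our tool is the derivative complex of Green and Lazarsfeld [GL], viewed as a tensor functor.

### 5.a. A bundle on the space of one-forms

Put $H=H^1(A,\mathbb C)=V\oplus\bar V$.

**Lemma 5.1.** *For $\mathscr N\in\mathscr C$ and $0\ne a\in H$, the complex $(H^\bullet(A,\mathscr N),a\,\cup)$ is exact outside degree zero.*

*Proof.* For any constructible complex $K$ and small $\varepsilon\ne0$, semicontinuity gives
$$\dim H^i(A,K\otimes e^{\varepsilon a})\le\dim H^i(H^\bullet(A,K),a\,\cup).$$
Equality holds if $K$ is the direct image of the constant sheaf on a smooth projective variety, since there the exponential map identifies the germs of resonance varieties with those of cohomology jump loci [BW, th. 1.4]. So equality also holds for the direct summands of such $K$. By the decomposition theorem, $\mathscr N$ is up to a shift such a summand, the variety being a power of $\tilde Z$. Now use lemma 4.1. ∎

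The cohomology in degree zero forms a vector bundle $\mathscr E(\mathscr N)$ on $H\setminus\{0\}$. It is equivariant for the action of $\mathbb G_m^2$ by Hodge types. The complex of a convolution is the tensor product of the complexes of the factors, and the complex of a flat line bundle is exact. So $\mathscr E$ is a tensor functor and comes from an equivariant principal $G$-bundle. Its characteristic classes lie in the completed equivariant cohomology ring
$$\mathbb Q[[t,u]]/(t^gu^g).$$

Put $x=e^t$ and $y=e^u$. For a representation $R$ of $\mathfrak g$, let $E(R)$ be the characteristic class given by the $W$-invariant power series $\sum e^\nu$, summed over the weights. It is compatible with sums and tensor products, and Adams operations act on it by rescaling $t$ and $u$. If $R$ comes from a simple object $\mathscr N$, then $E(R)$ is the Hodge polynomial
$$\sum(-1)^i\dim H^i(A,\mathscr N)^{p,q}\,x^py^q .$$
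Here the indices are shifted by the central character, so that $p+q=i$.

The first factor of $\mathbb G_m^2$ acts trivially on $\bar V\setminus\{0\}$, so it grades $\mathscr E(\mathscr N)$ there. The $p$-th piece has rank $\chi(\mathrm{gr}^p_F\mathrm{DR}\,\mathscr N)$, which is the dimension of the $p$-th weight space of $h$. Hence the grading is given by a conjugate of $h$, and we obtain an $L$-bundle on $\mathbb P\bar V$. By the splitting principle,
$$E(R)\equiv\sum_p(x/y)^pE_p(R)\pmod{u^g},\qquad E_p(R)=\sum_{\nu(h)=p}e^{\xi_\nu}\ \in\ \mathbb Q[u]/(u^g),$$
with Chern roots $\xi_\nu$ that are linear in $\nu$.

We call $E_p(R)$ a *row* of $R$, and the *top row* if $p$ is maximal. A row has a rank and Chern classes, and its Chern classes vanish in degrees above the rank. If $R$ comes from $\mathscr N$, then $E_p(R)$ is the Chern character of the cohomology bundle of the *row complex* on $\mathbb P\bar V$, whose terms are $\mathrm{gr}_F^pH^i(A,\mathscr N)\otimes\mathscr O(i)$.

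By complex conjugation the same statements hold over $V\setminus\{0\}$, with $t$ and $u$ interchanged and $h$ replaced by $-h$.

### 5.b. Hodge diamonds

**Lemma 5.2.** *Let $I,J\subset\mathbb Q$ have at most $g$ elements each. Suppose that $E\in\mathbb Q[[t,u]]/(t^gu^g)$ satisfies*
$$E\equiv\sum_{p\in I}x^pf_p(u)\pmod{u^g},\qquad E\equiv\sum_{q\in J}y^qf'_q(t)\pmod{t^g}.$$
*Then $E$ is a unique rational linear combination of the $x^py^q$ with $(p,q)\in I\times J$.*

*Proof.* The $x^p$ are linearly independent modulo $t^g$, and so are the $y^q$ modulo $u^g$. Comparing the two expressions in $\mathbb Q[t]/(t^g)\otimes\mathbb Q[u]/(u^g)$, we find unique numbers $n_{pq}$ with $f_p\equiv\sum_qn_{pq}y^q$ and $f'_q\equiv\sum_pn_{pq}x^p$. Then $E-\sum n_{pq}x^py^q$ is divisible by both $t^g$ and $u^g$. ∎

**Corollary 5.3.** *Let $R$ be irreducible, and let $I$ be the set of values of $h$ on it. If $|I|\le g$, then $E(R)$ is a unique combination of the $x^py^q$ with $p\in I$ and $q\in-I$. If $R$ comes from $\mathscr C$ and $\ell(R)\le g-1$, this combination is its Hodge polynomial.*

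*Proof.* Only the last claim needs an argument. The difference of the two polynomials is divisible by $(x-1)^g(y-1)^g$. It only involves total degrees between $1-g$ and $g-1$, because $H^{\pm g}$ vanishes for a simple non-negligible module. So it is zero. ∎

### 5.c. The outer Hodge numbers

**Theorem 5.4.** *Suppose that $\mathfrak g$ is simple. Let $R$ be a nontrivial irreducible representation on which $h$ takes $k+1$ values, the largest with multiplicity $r$. Then the top row of $R$ has $c_1<0$, and*
$$r+k\ge g.$$

*Proof.* Let $\mu$ be the highest weight. The weights of the top row add up to $r\bar\mu$, where $\bar\mu$ is the average of $\mu$ under the Weyl group of $L$. This is a nonzero dominant rational character of $L$. To prove $c_1<0$ we may therefore replace $\mu$ by a multiple of $\bar\mu$. So we assume for now that $r=1$ and that $R$ comes from $\mathscr N\in\mathscr C$.

Take the largest $p$ for which the row complex of $\mathscr N$ is nonzero. By hard Lefschetz this complex lives in degrees $0,\dots,g-1$. The classes of $\mathscr O,\dots,\mathscr O(g-1)$ are linearly independent, so the complex is not exact. Hence it belongs to the top row. Its cohomology is a line subbundle of a trivial bundle, so $c_1\le0$.

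Suppose that $c_1=0$. By the same linear independence, the row complex consists of a single line $\mathbb C\xi\subset H^0(A,\mathscr N)$. The class $\xi$ is killed by $\bar V$, and it is killed by $V$ because $p$ is maximal. In particular it is primitive. By the Hodge–Riemann relations, a multiple of its conjugate gives a class $\xi^*\in H^0(A,\mathscr N^\vee)$ that is killed by $H$ and satisfies $\langle\xi^*,\xi\rangle=1$.

Thus $\xi\otimes\xi^*$ is an invariant section of $\mathscr End\,\mathscr E(\mathscr N)$. Apply to it the map $\mathrm{End}(R)\to\mathfrak g$ that is dual to the action under the trace and Killing forms, and let the result act on $\mathscr E(\delta_Z)$. We obtain an equivariant endomorphism $\Xi$ of $\mathscr E(\delta_Z)$. Its characteristic polynomial is constant, so $\mathscr E(\delta_Z)$ splits into generalized eigenbundles.

At points of $\bar V\setminus\{0\}$ and of $V\setminus\{0\}$, the Hodge type of $\xi$ shows that $\xi\otimes\xi^*$ is the projector onto the line where $h$ is maximal. So at these points $\Xi$ acts on the weight space of $\nu$ by the scalar $(\mu,\nu)$.

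- Over $\bar V\setminus\{0\}$, the piece of $\mathscr E(\delta_Z)$ with $p=d$ is the one where $h$ is maximal. There $\Xi$ acts by the product of $\mu$ with the highest weight of $R_Z$, which is positive because $\mathfrak g$ is simple.
- Over $V\setminus\{0\}$, the piece with $q=d$ is the one where $h$ is minimal. There $\Xi$ acts by a negative number.

So no eigenbundle contributes to both pieces. By lemma 5.2, applied to each eigenbundle, the type $(d,d)$ does not occur in $H^\bullet(A,\delta_Z)$. But this is the type of the fundamental class of $Z$. The contradiction proves $c_1<0$.

Now return to the given $R$ and suppose that $r+k\le g-1$. By corollary 5.3 the top row is $n_0+\sum_{j\in J}n_jy^j$ for a set $J$ of $k$ positive integers. Its total Chern class is a polynomial $c(u)$ of degree at most $r$ with
$$c(u)\equiv\prod_{j\in J}(1+ju)^{n_j}\pmod{u^g}.$$
Hence the polynomial
$$\Bigl(c'(u)-c(u)\sum_{j\in J}\frac{jn_j}{1+ju}\Bigr)\prod_{j\in J}(1+ju)$$
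is divisible by $u^{g-1}$. Its degree is at most $r+k-1\le g-2$, so it vanishes. Therefore $n_j$ is the order of vanishing of $c$ at $-1/j$. In particular $c_1=\sum jn_j\ge0$, a contradiction. ∎

## 6. Classical groups

Assume now that $g\ge10$ and that $\mathfrak g$ is simple. By theorem 1.3 it is classical, of rank $m\ge g-1$. Let $S$ be its standard representation. Let $a_1\ge\dots\ge a_n$ be the values of $h$ on $S$, with multiplicity, and put $\ell=a_1-a_n$. We do not assume that $S$ comes from $\mathscr C$, but $S\otimes S^\vee$ always does.

**Lemma 6.1.** *If $\ell=1$, then the coefficients of $E(S)$ in total degree $\pm1$ are $-1$.*

*Proof.* By corollary 5.3, $E(S)$ has two terms of total degree zero and one term in each of the degrees $\pm1$. The latter have the same coefficient $-\kappa\in\mathbb Q$, because $\mathfrak g$ has no linear invariants. The top row has $c_1=-\kappa$, so $\kappa>0$.

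The coefficient of $E(S\otimes S^\vee)$ in total degree two is $\kappa^2$. Since $S\otimes S^\vee$ has at most two nontrivial summands, corollary 4.5(d) gives $\kappa^2\in\{0,1,2\}$. So $\kappa=1$. ∎

### 6.a. Wedge powers

**Proposition 6.2.** *If $R_Z$ is the fundamental representation in $\bigwedge^kS$ with $2\le k\le n/2$, then $Z$ is a sum.*

*Proof.* We have $d=\sum_{j\le k}(a_j-a_{n+1-j})$. Let $r$ be the smaller of the multiplicities of $a_1$ and $a_n$. If $k\le r$, then $d=k\ell$ and corollary 4.5(c) applies.

Suppose that $k>r$. Theorem 5.4 for $S$ and $S^\vee$ gives $r\ge g-\ell$. Since $1\le \ell\le d\le g-1$, we get
$$g-1\ \ge\ d\ \ge\ r\ell+(a_{r+1}-a_{n-r})\ \ge\ (g-\ell)\ell\ \ge\ g-1 .$$
So $a_{r+1}=a_{n-r}$, and $h$ takes at most three values on $S$. Then theorem 5.4 gives $r\ge g-2$. Hence $\ell=1$ and $r=d=g-1$.

Put $x=y$ and $s=y+y^{-1}-2$. Modulo $s^g$ we have $E(S)=n-s$ by lemma 6.1, so
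$$\sum_jE\bigl({\textstyle\bigwedge^j}S\bigr)z^j=\frac{(1+z)^{n+2}}{(1+yz)(1+y^{-1}z)}=\sum_i(-s)^iz^i(1+z)^{n-2i}.$$
The two multiplicities $r<n-r$ differ, so $\mathfrak g=\mathfrak{sl}_n$ and $R_Z=\bigwedge^kS$. Comparing coefficients of $s^dz^k$ gives
$$1=\dim H^d(A,\delta_Z)=\binom{n-2d}{k-d}.$$
This is impossible since $0<k-d<n-2d$. ∎

### 6.b. Spin representations

In this subsection $\mathfrak g=\mathfrak{so}_n$, and spin representations include half-spin representations. Their level is $a_1+\dots+a_m$ for odd $n$, and at least $a_1+\dots+a_{m-2}$ for even $n$.

**Lemma 6.3.** *If a spin representation has level at most $g-1$, then $\ell\le2$.*

*Proof.* Let $h$ take $k+1$ values on $S$, and let $r$ be the multiplicity of $a_1=\ell/2$. Then $r+\ell\ge r+k\ge g$. Suppose that $\ell\ge3$.

If $r\ge3$, the level is at least $\min(r,m-2)\cdot\ell/2\ge3(g-3)/2>g-1$.

If $r\le2$, then $k\ge8$, so $h$ takes at least five nonnegative values. The three largest therefore enter the above sums, and they are at least $k/2$, $k/2-1$ and $k/2-2$. So the level is at least $(r+2)(g-r)/2-3>g-1$. ∎

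**Proposition 6.4.** *If $R_Z$ is a spin representation, then $Z$ is a divisor and $4g-4\le n\le4g-2$. Moreover $\chi(\delta_Z)\in\{2^{2g-3},2^{2g-2}\}$ and $\chi(\omega_{\tilde Z})=2^{1-g}\chi(\delta_Z)$.*

*Proof.* The top row of $R_Z$ is a polynomial in $y$ of degree $d\le g-1$, with integer coefficients and leading coefficient $(-1)^d$. We compare this with its expression in terms of $S$.

*Step 1: The case $\ell=1$ does not occur.* Here $n=2m$, and the top row of $S$ is $m+1-y$ by lemma 6.1. So the top rows of the two half-spin representations are
$$y^{-1/2}\qquad\text{and}\qquad y^{-1/2}(m+1-y^{-1}).$$
In the first, the coefficient of $y-1$ is $-1/2$. In the second, the coefficients of $(y-1)^2$ and $(y-1)^3$ are $3(m-4)/8$ and $-5(m-6)/16$, which are not both integers.

*Step 2: The diamond of $S$.* Thus $\ell=2$. For even $n$ we have $a_m=0$, since otherwise the Hodge indices of $R_Z$ would all have the same parity, contrary to corollary 4.5(b). For either parity of $n$ it follows that $d$ is the multiplicity of $a_1=1$. So $d\ge g-2$ by theorem 5.4. Put $\rho=m-d$; then $\rho\ge 1$ for even $n$.

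We use corollary 5.3 and the self-duality of $S$. Since the top pieces over $\bar V$ and over $V$ both have rank $d$, we can write
$$E(S)=e\,(xy+x^{-1}y^{-1})-b\,(x+x^{-1}+y+y^{-1})+f\,(xy^{-1}+x^{-1}y)+\text{const},$$
with $f=d+b-e$. The top row $f-by+ey^2$ has total Chern class
$$\sum_k c_ku^k=(1+u)^{-b}(1+2u)^e,$$
and $b>2e$ by theorem 5.4.

The two nontrivial summands of $S\otimes S$ come from $\mathscr C$ and have level four. Their coefficients of $x^2y^2$ are $(e^2\pm e)/2$. So $e\in\{0,\pm1\}$ by corollary 4.5(d). In both summands the coefficient of $x^2y$ is $-eb$.

If $e\neq0$, then the top row complex of one of these summands ends in a surjection $\mathscr O(3)^{eb}\to\mathscr O(4)$ on $\mathbb P^{g-1}$. Hence $eb\ge g$, which together with $b>2e$ excludes $e=-1$. If $e=0$, then $c_{g-1}\ne0$, so $d=g-1$. We are left with two cases:
$$e=0,\quad b>0,\quad d=g-1\qquad\text{or}\qquad e=1,\quad b\in\mathbb Z,\quad b\ge g.$$

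*Step 3: The Euler class.* Let $n$ be even. We claim that both half-spin representations have the same class $E$, unless $\rho=d=g-1$. The difference of their characters is a multiple of the Pfaffian. So it suffices to show that the corresponding characteristic class $\mathrm{eu}$, which is homogeneous of degree $d+\rho$, vanishes.

Over $\bar V\setminus\{0\}$, the class $\mathrm{eu}$ is the product of the Euler class of the middle row and the equivariant top Chern class of the top row. The same holds over $V\setminus\{0\}$. Writing $(1-z)^f(1+z)^e=\sum C_kz^k$, we get numbers $\varepsilon,\varepsilon'$ with
$$\mathrm{eu}\equiv\varepsilon\, u^\rho\sum_{k\le d}C_kt^{d-k}u^k\pmod{u^g},\qquad \mathrm{eu}\equiv\varepsilon'\,t^\rho\sum_{k\le d}C_ku^{d-k}t^k\pmod{t^g}.$$
If $\rho\ge g$ we are done. Otherwise put $j=g-1-\rho$, so that $0\le j\le g-2$. We have $C_0=1$. For $j\geq 1$ we have $|C_j|>1$: if $e=0$ it equals $\binom fj$ with $f>g-1$, and if $e=1$ it equals $\binom fj-\binom f{j-1}$ with $f\ge2g-3$.

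Now compare the coefficients of $t^{g-1}u^{d-j}$ and of $u^{g-1}t^{d-j}$ in the two expressions. For $d=g-2$ this gives $\varepsilon'C_j=\varepsilon C_j=0$. For $d=g-1$ it gives $\varepsilon=\varepsilon'C_j$ and $\varepsilon'=\varepsilon C_j$. So $\varepsilon=\varepsilon'=0$ unless $d=g-1$ and $j=0$, as claimed.

*Step 4: The leading coefficient.* The exception in step 3 is the case $n=4g-4$ of the proposition, so we exclude it. Put $\sigma=\rho$ for odd $n$ and $\sigma=\rho-1$ for even $n$.

The top row of $R_Z$ is the square root of the determinant of the top row of $S$, times a spin class of the middle row of $S$. That middle row is $\text{const}-b(y+y^{-1})$. So the top row of $R_Z$ equals
$$y^{e-b/2}\cdot2^\sigma\cosh(u/2)^{-b}=2^\sigma y^e\Bigl(\frac{1+y}2\Bigr)^{-b}=\sum_k2^{\sigma-k}c_k(y-1)^k .$$
Integrality and the value of the leading coefficient give
$$|c_d|=2^{d-\sigma}\le2^d\qquad\text{and}\qquad 2c_{d-1}/c_d\in\mathbb Z .$$

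If $e=1$, then $|c_d|=\binom{b+d-2}{d-1}\frac{b-d-1}{d}$. This is either zero or at least the Catalan number $\frac1d\binom{2d}{d-1}$, which exceeds $2^d$ for $d\ge5$.

So $e=0$ and $d=g-1$. Then $2d/(b+d-1)$ is an integer, and hence $b\in\{1,d+1\}$. For $b=d+1$ we would get $|c_d|=\binom{2d}d>2^d$. Thus $b=1$ and $\sigma=d$, which means $n=4g-3$ or $n=4g-2$.

In all three cases $R_Z$ has dimension $2^{d+\sigma}$ and top Hodge number $2^\sigma$, with $\sigma\in\{g-2,g-1\}$. ∎

### 6.c. Conclusion

*Proof of theorem 1.2.* Let $Z$ be indecomposable. By corollary 4.5(c) and theorem 1.3, $R_Z$ is a fundamental representation of a classical simple Lie algebra. By propositions 6.2 and 6.4 it is the standard representation or its dual. So the group is big.

Conversely, suppose that the group is big and that $Z=Y_1+Y_2$ is a sum. Then $\ell=d\ge2$. By the decomposition theorem, $\delta_Z$ is a summand of $\delta_{Y_1}*\delta_{Y_2}$ as a Hodge module. So $\mathfrak g$ is a simple factor of the Lie algebra attached to $\delta_{Y_1}\oplus\delta_{Y_2}$, and it acts nontrivially on one of the $R_{Y_i}$. The level of $R_{Y_i}$ is at most $\dim Y_i<d$. Hence some fundamental representation of $\mathfrak g$ has level less than $\ell$.

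The fundamental representations in wedge powers have level at least $\ell$, so this must be a spin representation. Lemma 6.3 then gives $\ell=2$. By theorem 5.4 the value $a_1=1$ has multiplicity at least $g-2$, so the spin representation has level at least $g-3>\ell$. This is a contradiction. ∎
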